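\documentclass[10pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{si}[thm]{Situation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\oo}{\omega}
\newcommand{\mE}{\mathscr{E}}
\newcommand{\mF}{\mathscr{F}}
\newcommand{\mH}{\mathscr{H}}
\newcommand{\mO}{\mathscr{O}}
\newcommand{\tb}{\textbf}
\DeclareMathOperator\rk{rank}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\sy{Sym}
\DeclareMathOperator\diag{diag}

\begin{document}
\title{The Bertram-Feinberg-Mukai Problem with Imposed Ramification}
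\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
For a general pointed curve $(C,P)$, in any genus and any characteristic, we find all vanishing sequences at $P$ for which the locus of stable rank two bundles with determinant $\oo_C$ or $\oo_C(-P)$ has a component of the expected dimension. The answer consists of the non-negativity of that dimension, a set of linear inequalities, and an explicit list of exceptions. The theorem contains the existence portion of the Bertram-Feinberg-Mukai Conjecture, and it yields the analogous statement for the determinant $\oo_C(-D)$ with $D$ a general effective divisor.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The classical Brill-Noether Theorem says which numbers of sections occur for line bundles of a given degree on a general curve. Eisenbud and Harris \cite{EH} refined it by deciding which \textit{vanishing sequences} occur at a general point, and this pointed form is the one that enters degeneration arguments. Here we study the pointed problem in rank two.

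Bertram, Feinberg \cite{BF} and Mukai \cite{Muk} observed that the stable rank two bundles with canonical determinant and $k$ sections form a Lagrangian degeneracy locus, of expected dimension $3g-3-\binom{k+1}{2}$. The existence portion of their conjecture asks for such bundles whenever this number is non-negative. With $k_1=\lfloor k/2\rfloor$, this is a range of the form $g\ge\frac23k_1^2+O(k_1)$. Teixidor i Bigas \cite{T1} produced a component of the expected dimension for $g\ge k_1^2+O(k_1)$, and Lange, Newstead and Park \cite{LNP} obtained further non-emptiness results from the class of the locus. Zhang \cite{Z} lowered the leading coefficient from $1$ to $\frac{11}{12}$. Individual genera have been settled since then: several between $14$ and $31$ in \cite{CGZ}, genus $13$ in \cite{FJP}, and the case $(g,k)=(16,9)$ in \cite{FV}. For a determinant $\oo_C(-D)$ the expected dimension is due to Osserman \cite{O1}, and Osserman and Teixidor i Bigas \cite{OT} proved existence in a range of degrees.

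We treat all these loci as instances of one problem. Let $\ep\in\{0,1\}$, and let $a=(a_1\le\dots\le a_k)$ be a sequence of non-negative integers in which no value occurs three times. Denote by $B^\ep_a(C,P)$ the locally closed subscheme of the moduli space of stable rank two bundles with determinant $\oo_C(-\ep P)$ on which $H^0(F)$ has vanishing sequence exactly $a$ at $P$. Put
$$\la=\{2a_i+\ep+1\mid 1\le i\le k\}\cup\{2a_i+\ep+2\mid a_i=a_{i+1}\},\qquad \rho=3g-3-\sum_{n\in\la}n .$$
The set $\la$ indexes a Schubert condition, and $\rho$ is the expected dimension of $B^\ep_a(C,P)$. Write $[m,n]=\{m,m+1,\dots,n\}$.

\begin{thm}\label{main}
Let $(C,P)$ be a general pointed curve of genus $g\ge2$ over an algebraically closed field. Then $B^\ep_a(C,P)$ has a component of dimension $\rho$ if and only if
\begin{equation}\label{ineq}
\rho\ge0,\qquad a_k\le g-2,\qquad a_k+a_i+(k-i)\le g-\ep\quad(1\le i<k),
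\end{equation}
and we are in none of the following cases:
\begin{enumerate}
\item[(E0)] $g=2$ and $\la=\{1,2\}$;
\item[(E1)] $g\ge5$, $\rho=0$ and $\la=(\{n\}\cup[n+2,N])\setminus\{0\}$, with $n\ge0$, $N\ge n+3$;
\item[(E2)] $g\ge5$, $\rho=0$ and $\la=\{1\}\cup[3,N-1]\cup\{N+1\}$, with $N\ge6$;
\item[(E3)] $g\ge5$, $\rho=0$ and $\la=\{1,2,3\}\cup[5,N]$, with $N\ge6$;
\item[(E4)] $g\ge5$, $\rho=1$ and $\la=\{1\}\cup[3,N]$, with $N\ge6$.
\end{enumerate}
When these conditions hold, there is a generically smooth component of dimension $\rho$.
\end{thm}

The sets $\la=[m+1,m+k]$ give an unpointed statement.

\begin{cor}\label{cor}
Let $C$ be a general curve of genus $g\ge2$, let $D$ be a general effective divisor of degree $m$ with $0\le m\le g-1$, and let $k\ge1$. Suppose
$$\rho=3g-3-\tbinom{k+1}{2}-km\ge0 .$$
Exclude the case $(g,m,k)=(2,0,2)$ and the cases $m=1$, $\rho=0$, $g\ge5$. Then the locus of stable rank two bundles with determinant $\oo_C(-D)$ and at least $k$ sections has a generically smooth component of dimension $\rho$.
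\end{cor}

For $m=0$ this extends \cite[Theorem 1.1]{Z} to the whole conjectured range, and to every characteristic.

Like the theorem of \cite{Z}, ours concerns the existence of one component of the right dimension. We show that $B^\ep_a(C,P)$ is empty if the second or third condition in \eqref{ineq} fails. We do not show that it is empty when $\rho<0$, nor that all of its components have dimension $\rho$. In cases (E1)--(E4), what we prove is that any component would have dimension greater than $\rho$. For canonical determinant without ramification, such questions are the subject of the Petri theorem of Teixidor i Bigas \cite{T2}, which is not used here.

The proof is an induction on the genus of a rational nodal curve. At each step we identify two points close to $P$ and compute explicitly the limit of the vanishing conditions. This is a variant of the degeneration to elliptic chains in \cite{T1,Z}. From \cite{Z} we take the idea of following the lines in the fiber at $P$ attached to non-repeated vanishing orders. Our induction hypothesis says that $\rho+3$ of these lines can be prescribed at will, and this allows all three gluing parameters of every node to be used. The Lagrangian description is that of \cite{Muk}, and the stability argument is a case of Osserman's $\ell$-stability \cite{O3}.

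The paper is organized as follows. Section 3 translates vanishing sequences into Schubert conditions, and Section 4 proves that the conditions of Theorem \ref{main} are necessary. Section 5 sets up the induction, and Section 6 gives three constructions that raise the genus. The proof is completed in Section 7, using a combinatorial statement established in the appendix.

\section{Notations and Convention}
\noindent\tb{Notation 1\ }Fix a \textit{parity} $\ep\in\{0,1\}$. A \textit{level} is an integer $c\ge0$ with $c\not\equiv\ep\pmod 2$. A \textit{profile} is a finitely supported function $\mu$ from levels to $\{0,1,2\}$, with $\mu(0)=1$ if $\ep=1$. A level is \textit{single} if $\mu(c)=1$ and \textit{double} if $\mu(c)=2$. The set of single levels is $I(\mu)$.

\smallskip\noindent\tb{Notation 2\ }We write a profile as a word, $\mu(1)\mu(3)\cdots$ if $\ep=0$ and $*\mu(2)\mu(4)\cdots$ if $\ep=1$. Final zeros are dropped, and exponents denote repetition.

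\smallskip\noindent\tb{Notation 3\ }List the positive levels as $c_1\ge\dots\ge c_k$, each $c$ appearing $\mu(c)$ times. Profiles correspond to vanishing sequences by $c_j=2a_{k+1-j}+\ep+1$. The last two conditions in \eqref{ineq} become
$$(\mathrm I_1)\quad c_1\le 2g-2,\qquad\qquad(\mathrm I_j)\quad c_1+c_j+2j\le 2g+4\quad(2\le j\le k).$$
They are void if $k=0$.

\smallskip\noindent\tb{Notation 4\ }For a finite set $\la$ of positive integers, $|\la|$ is the \textit{sum} of its elements. For sets of levels or corners, such as $R$ and $S$ below, $|\cdot|$ is the cardinality. A \textit{run} of $\la$ is a maximal set of consecutive elements. A \textit{corner} is an integer $n\ge0$ such that $n+1$ begins a run. To \textit{remove} the corner $n$ is to replace $n+1$ by $n$, or to delete $1$ if $n=0$.

\smallskip\noindent\tb{Notation 5\ }For $R\subset I(\mu)$, let
$$\la(\mu,R)=\{c>0\mid \mu(c)\ge1,\ c\notin R\}\cup\{c+1\mid\mu(c)=2\text{ or }c\in R\}.$$
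For each parity, every $\la$ arises from a unique pair $(\mu,R)$, and $R$ is the set of those corners of $\la$ which are levels. The set in Theorem \ref{main} is $\la(\mu,\emptyset)$. Put $|\mu|=|\la(\mu,\emptyset)|$ and $\rho(g,\mu)=3g-3-|\mu|$. Then $|\la(\mu,R)|=|\mu|+|R|$.

\smallskip\noindent\tb{Notation 6\ }Let $\det F=\oo_C(-\ep P)$. For $n=2i+\ep$ put $F_n=F(-iP)$. Thus $\det F_n=\oo_C(-nP)$, and $h^0(F_{-n})=h^0(F_n)+n$ by duality. The fibers $\PP(F_n|_P)$ are all canonically identified. For a level $c$ and a point $w$ of this projective line, $F_c(w)\subset F_{c-1}$ is the subsheaf of sections whose value at $P$ lies in $w$.

\smallskip\noindent\tb{Convention\ }The base field $K$ is algebraically closed, of any characteristic. A rank two bundle $F$ on an irreducible nodal curve is stable (resp.\ semi-stable) if $\chi(L)<\chi(F)/2$ (resp.\ $\le$) for all rank one subsheaves $L$. Parameter spaces are shrunk without comment.

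\section{Vanishing Sequences as Schubert Conditions}
\begin{si}\label{sit}
Let $U$ be a smooth variety, $\mH$ a vector bundle on $U$ with a perfect alternating form, and $W\subset\mH$ a Lagrangian sub-bundle. A \textit{full flag} is a decreasing chain of sub-bundles $\mF_n$, $|n|\le M$, with $\rk\mF_n=\rk W-n$ and $\mF_{-n}=\mF_n^\perp$. A \textit{half flag} is such a chain indexed only by $n\equiv\ep\pmod2$. We always take $M$ so large that the smallest members meet $W$ trivially.
\end{si}

At $u\in U$, let $h(n)=\dim(W_u\cap\mF_{n,u})$. A full flag has \textit{position} $\la=\{n\ge1\mid h(n-1)>h(n)\}$, and a half flag has \textit{profile} $\mu(c)=h(c-1)-h(c+1)$. The \textit{stratum} through $u$ is the determinantal subscheme where every map $W\to\mH/\mF_n$ has the same rank as at $u$. On the stratum of a half flag, for each single level $c$, the image of $W\cap\mF_{c-1}$ in $\mF_{c-1}/\mF_{c+1}$ is a line sub-bundle $\ell_c$. Completing a half flag to a full flag amounts to choosing a line $w_c\subset\mF_{c-1}/\mF_{c+1}$ for every level $c$.

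\begin{lem}\label{schubert}
\begin{enumerate}
\item A stratum is locally cut out by $|\la|$, resp.\ $|\mu|$, equations.
\item Complete a half flag by lines $w_c$, and let $R=\{c\in I(\mu)\mid \ell_c=w_c\text{ at }u\}$. The position at $u$ is $\la(\mu,R)$. Near $u$, the stratum of the full flag is cut out in that of the half flag by the equations $\ell_c=w_c$, $c\in R$.
\end{enumerate}
\end{lem}
\begin{proof}
The space $W\cap\mF_c$ is the kernel of $W\cap\mF_{c-1}\to(\mF_{c-1}/\mF_{c+1})/w_c$. This map is zero if $\mu(c)=0$, is onto if $\mu(c)=2$, and factors through $\ell_c$ if $\mu(c)=1$. This gives (2).

A full flag is locally constant in a suitable symplectic frame. Its stratum is then the pre-image of a Schubert stratum of codimension $|\la|$ in the Lagrangian Grassmannian; see \cite{FP}. This holds as schemes. Indeed, take a symplectic basis in which $W_u$ and all $\mF_n$ are coordinate subspaces. Nearby Lagrangians are graphs of symmetric matrices, and each rank condition says that certain entries vanish. The case of a half flag follows from (2) with $R=\emptyset$.
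\end{proof}

We call the flag \textit{transverse} at $u$ if the equations in (1) have independent differentials at $u$. Two consequences will be used often. If a pull-back of the flag is transverse at a point, then the flag is transverse at the image of that point. If $U\to T$ is smooth and the flag is transverse at $u$ on the fiber through $u$, then the stratum is smooth over $T$ at $u$.

\begin{lem}\label{exchange}
Suppose a full flag is transverse at $u$, with position $\la'$. Consider one of the following.
\begin{enumerate}
\item $\la'$ is obtained from $\la$ by removing a set $S$ of corners, all of the same parity. Let $\tilde U\to U$ parametrize the ways of replacing each $\mF_n$, $n\in S$, by a different subspace of the same rank between $\mF_{n+1}$ and $\mF_{n-1}$.
\item $\la=\la'\sqcup\{1,2\}$. Let $\tilde U\to U$ parametrize the ways of replacing $\mF_0$ by a Lagrangian $\mF_0'$ with $\mF_0'\cap\mF_0=\mF_2$, and keep only the members of even index.
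\end{enumerate}
Then there is a point over $u$ at which the new flag is transverse and has position $\la$, resp.\ the profile of parity $0$ belonging to $\la$. Near this point its stratum maps isomorphically to the stratum of the old full flag, resp.\ half flag.
\end{lem}
\begin{proof}
Forget the members being replaced. On the stratum of the remaining chain, $W$ induces a line in each $\mF_{n-1}/\mF_{n+1}$, resp.\ a Lagrangian plane in $\mF_{-2}/\mF_2$. At $u$ these are complementary to the old members. So near $u$ this stratum is the old stratum, and the induced subspaces define a section of $\tilde U$ over it. The new stratum is the image of that section. Its codimension has grown by $|S|$, resp.\ $3$, which is $|\la|-|\la'|$.
\end{proof}

A family $F$ of bundles with determinant $\oo_C(-\ep P)$ gives a half flag. Take $\mH=F_{-M}/F_M$ with the form $\operatorname{Res}_P(s\wedge s')$, take $W=H^0(F_{-M})$, and take $\mF_n=F_n/F_M$. Then $h(n)=h^0(F_n)$, so the profile records the vanishing sequence as in Notation 3. The cokernel of $W\to\mH/\mF_n$ is the first direct image of $F_n$. Hence the strata depend only on the family, and they define the scheme structure of $B^\ep_a(C,P)$. The point $\ell_c\in\PP(F|_P)$ is the common direction at $P$ of the sections of $F_{c-1}$.

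\section{Restrictions on Vanishing Sequences}
In this section $(C,P)$ is a general smooth pointed curve. We use the pointed Brill-Noether Theorem (\cite{EH}, and \cite[Theorem 1.1]{O2} in any characteristic) in the following form. Let $\deg L=g-1-e$, and let $o_1>o_2>\cdots$ be the orders at $P$ of the sections of $L(mP)$, regarded as rational sections of $L$. Then $\sum_i\max(0,o_i+i+e)\le g$.

Suppose $e,m\ge0$, and put $r=h^0(L)$, $s=h^1(L(mP))$ and $d=h^0(L(mP))-r=s+m-e-r\ge0$. The first $r$ terms of the sum are at least $r+e$, and the next $d$ terms are at least $s$. So, if $r\ge1$,
\begin{equation}\label{BN}
g\ge(o_1+1+e)+(r-1)(r+e)+sd\ge r(r+e)+sd .
\end{equation}

\begin{prop}\label{nec1}
The profile of a stable bundle $F$ satisfies all the inequalities $(\mathrm I_j)$, and is not as in \textup{(E0)}.
\end{prop}
\begin{proof}
Stability gives $(\mathrm I_1)$. Let $j\ge2$, $m=c_j-1$ and $b=(c_1-c_j)/2$. Then $h^0(F_m)\ge j$, and some section of $F_m$ vanishes to order $b$ at $P$. Let $L\subset F_m$ be the line sub-bundle it generates. The quotient is $\oo_C(-mP)\otimes L^{-1}$, so $j\le r+s$. Also $o_1\ge b$, and $m\le 2e$ by stability.

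Inequality $(\mathrm I_j)$ reads $j+m+b\le g+1$, and $j+m\le 2r+e+d$. By \eqref{BN} it suffices to show that $d\le(r-1)(r-2+e)+sd$. This is clear if $s\ge1$. If $s=0$, then $r\ge2$ and $d\le e$, so it holds again.

In case (E0), the wedge product of two independent sections vanishes at some point. Hence some non-zero section vanishes there, contradicting stability.
\end{proof}

\begin{prop}\label{nec2}
In cases \textup{(E1)--(E4)}, $B^\ep_a(C,P)$ has dimension greater than $\rho$ at each of its points.
\end{prop}
\begin{proof}
Let $F\in B^\ep_a(C,P)$. Put $n=0$ in (E2) and (E4), and $n=2$ in (E3). In all four cases $|[n+1,N]|=3g-2$. We first construct a bundle $E$ with $\det E=\oo_C(-nP)$ and $h^0(E)=N-n$, and then move $F$ among the Hecke transforms of $E$. Passing to a subsheaf of colength one lowers $h^0$ by at most one. By semi-continuity, lower bounds on the numbers $h^0(F'_j)$ suffice to show that a bundle $F'$ near $F$ has the same profile.

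(E1) Let $E=F_n(\ell_n)$. As $F'_{n+1}\subset E$ runs through the $\PP^1$ of subsheaves of colength one, we have $h^0(F'_{n-1})\ge N-n$ and $h^0(F'_{n+1})\ge N-n-1$. So the profile is constant near $F$.

(E2), (E4) The bundle $G_1=F_1(\ell_1)$ has $N-1$ sections. Let $E=G_0(\ell_0)$, where $\ell_0$ is the line attached to $G$. The pairs of inclusions $E\supset G_1'\subset F_0'$ of colength one form an irreducible surface. On it $h^0(F'_0)\ge N-1$, and $h^0(F'_j)\ge N-j$ for $j\ge2$. In case (E4) the profile is thus constant near $F$. In case (E2), $N$ is even and $h^0(F'_{N-2})=2$ near $F$. The remaining condition $h^0(F_N')\ge1$ is the vanishing of one $2\times2$ determinant, so it holds along a curve through $F$.

(E3) Let $G_3=F_3(\ell_3)$. Then $h^0(G_3)=N-3$ and $h^0(G_1)=N-2$, so level $2$ is single for $G$. Let $E=G_2(\ell_2)$, and move $G'_3\subset E$ in a $\PP^1$. Near $G$ we still have $h^0(G_3')=N-3$ and $h^0(G'_1)=N-2$. So the bundles $F_0'=G_0'(\ell_0)$ form a family through $F$ with $h^0(F'_0)=N-1$. Since $F_4'\subset G_3'\subset F_2'$, the profile is constant near $F$.

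Each family has dimension at least $\rho+1$. It remains to show that its members near $F$ are pairwise non-isomorphic.

We claim that $E$ is stable. A Hecke transform of a stable bundle is semi-stable, and a semi-stable bundle of odd degree is stable. So $E$ is semi-stable. If it is not stable, then $n=2e$ and $E$ is an extension of two line bundles of degree $g-1-e$. Let $L$ be the one with more sections, and let $j=N-n\le r+s$. By \eqref{BN} with $m=n$,
$$g\ge r^2-rs+s^2+(r+s)e\ge (j^2+2jn)/4 .$$
Together with $6g-4=j^2+2jn+j$, this gives $j^2+2jn\le2j+8$. Hence $j\le4$ and $g\le4$, a contradiction.

Now let $F'$ be stable with $\det F'=(\det E)(-iP)$, where either $i=1$, or $i=2$ and the degrees are even. No integer lies strictly between the two slopes, so no map $F'\to E$ has rank one. The determinant is therefore a quadratic form on $\Hom(F',E)$, with values in $H^0(\mO_C(iP))=K$, which has no non-trivial zero. Thus $\dim\Hom(F',E)\le1$, and distinct stable subsheaves of $E$ of this kind are non-isomorphic.

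This applies to $F'_{n+1}\subset E$ in case (E1), and to $F'_{n+2}\subset E$ in the other cases. In the latter, $h^0(F_n)<h^0(E)$. Hence $F'_{n+2}\ne E(-P)$ near $F$, and $F'_{n+2}$ determines $G'_{n+1}=F'_{n+2}+E(-P)$.
\end{proof}

\section{General Framework and Terminologies}
\subsection*{Prescribing the Lines at a Point}
Let $C$ be an irreducible rational curve with $g$ nodes, and let $x$ be a coordinate on its normalization such that $P=\{x=0\}$ is a smooth point of $C$. A \textit{framed family of genus $g$} is a bundle $F$ on $C\times U$, with $U$ smooth and $\det F\cong\oo_C(-\ep P)$, together with a trivialization of $\PP(F|_{P\times U})$. On its stratum of profile $\mu$, the lines $\ell_c$ define a morphism to $(\PP^1)^{I(\mu)}$.

\begin{defn}
A \tb{target} for $(\mu,R)$ is an injective map $w:R\to\PP^1$ together with a finite set $\Sigma\subset\PP^1$ containing $w(R)$. A morphism $\ell:Y\to(\PP^1)^{I(\mu)}$ \tb{attains} the target at $y\in Y$ if:
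\begin{enumerate}
\item $(\ell_c)_{c\in R}:Y\to(\PP^1)^R$ is smooth at $y$ and takes the value $w$ there;
\item the points $\ell_c(y)$, $c\notin R$, are pairwise distinct and lie outside $\Sigma$.
\end{enumerate}
The triple $(g,\mu,R)$ is \tb{realizable} if every target is attained by the lines of some framed family of genus $g$, at a transverse point of profile $\mu$ where the bundle is stable. With semi-stable in place of stable, we say \tb{weakly realizable}.
\end{defn}

\begin{rem}\label{open}
Suppose $Y$ is smooth over a curve $T$, and the restriction of $\ell$ to one fiber attains a target at $y$. Then the locus $\{\ell_c=w_c,\ c\in R\}$ is smooth over $T$ at $y$. So the target is attained on the general fiber, inside any given neighborhood of $y$.
\end{rem}

\subsection*{Adding a Node near the Marked Point}
Start with a framed family $F$ of genus $g-1$ and parity $\ep$. Choose a basis $e_1,e_2$ of $F$ near $P$ with $e_1\wedge e_2=x^\ep dx$. Any basis of $F|_P$ can be extended in this way, after rescaling the isomorphism on determinants.

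Fix $q\in K\setminus\{0,1\}$, and let $t$ be a parameter near $0$. Let $F^+\supset F$ be the bundle with local basis $e_1/(x-t)$, $e_2/(x-qt)$. We write its rational sections in this basis as $p=\sum p_ix^i$, where $p_i=(p_i^1,p_i^2)\in K^2$, and we denote the standard basis of $K^2$ by $f_1,f_2$. At $t=0$ we have $F^+=F(P)$, and
\begin{equation}\label{old}
F_{2i+\ep}=\{p\in x^{i+1}\mO^2\}.
\end{equation}

For $t\ne0$, let $C_t$ be the curve obtained by identifying $x=t$ with $x=qt$. Let $\Phi$ be a $2\times2$ matrix with $\det\Phi=q^{-\ep}$. It may depend regularly on $t$ and on further parameters. Define a bundle on $C_t$ by
$$E=\{p\in F^+\mid p(qt)=\Phi p(t)\}.$$
The wedge product of two sections is $\det(p,p')\,x^\ep dx/((x-t)(x-qt))$. Its residues at $t$ and $qt$ are opposite, so $\det E\cong\oo_{C_t}(-\ep P)$.

For $M'\gg M$, the sum of the residues of this product makes
$$\mH=x^{-M'}\mO^2\big/x^{M'-\ep}(x-t)(x-qt)\mO^2$$
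a symplectic bundle, also at $t=0$, and $W=H^0(F^+(M'P))$ is a Lagrangian sub-bundle. For $t\neq0$, the twists $E_n$ give a half flag $\mE_n\subset\mH$ whose strata are those of the family $E$. The same holds for the twists of $E'=\{p\in E\mid p(0)\in Kf_1\}$, which has the opposite parity. At $t=0$, the sheaves \eqref{old} give a half flag $\mF_n\subset\mH$ whose strata are those of $F$. In each construction we shall extend $\mE_n$ across $t=0$ and compare it with $\mF_n$.

\begin{lem}\label{stab}
Fix a parameter point with $t=0$ at which $F$ is semi-stable. At all nearby points with $t\ne0$, the bundle $E$ is semi-stable, and it is stable if $F$ is. If $\Phi f_1\notin Kf_1$ at the given point, then $E'$ is stable at all nearby points with $t\neq0$.
\end{lem}
\begin{proof}
Blow up $C\times\A^1$ at $(P,0)$, and identify the sections $x/t=1$ and $x/t=q$. This extends the family $C_t$ by the fiber $C\cup_PB$, where $B$ is a rational curve with one node. The formulas for $E$ and $E'$ define bundles on the extended family. Both restrict to $F(P)$ on $C$.

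On the normalization of $B$, the bundle $E$ is trivial, so $E|_B$ is semi-stable. The bundle $E'$ becomes $\mO f_1\oplus\mO(-1)f_2$ and has $\chi(E'|_B)=-1$. A rank one subsheaf with $\chi\ge0$ would have to be glued from $\mO f_1$. So $E'|_B$ is stable if $\Phi f_1\notin Kf_1$.

Let $G$ be $E$ or $E'$, and suppose the assertion fails. Then it fails generically along a curve through the given point. After a base change, a destabilizing subsheaf has a flat limit $L_0$ on $C\cup B$, of rank one on both components. Let $L_C$ and $L_B$ be the saturations of its images in $G|_C$ and $G|_B$. The gluing at $P$ imposes at least one condition on $L_C\oplus L_B$. Hence
$$\chi(L_0)\le\chi(L_C)+\chi(L_B)-1\le\tfrac12\big(\chi(G|_C)+\chi(G|_B)-2\big)=\tfrac12\chi(G).$$
The second inequality is strict if one of the restrictions is stable. This is a contradiction.
\end{proof}

\section{General Induction Arguments}
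\subsection{The First Construction}
This construction changes the parity.

\begin{prop}\label{first}
Let $S\subset R\subset I(\mu)$ with $|S|\le3$. Remove the corners in $S$ from $\la(\mu,R)$, and write the result as $\la(\mu',R')$, where $\mu'$ has the opposite parity. If $(g-1,\mu',R')$ is weakly realizable, then $(g,\mu,R)$ is realizable.
\end{prop}
\begin{proof}
Let $\ep$ be the parity of $\mu'$. Take $\Phi f_1=f_2$ and $\Phi f_2=-q^{-\ep}f_1$, and use the bundle $E'$. Put $y=x/t$. For $n=2i+\ep+1$, the twist $E'_n$ has the basis $y^if_1$, $y^{i+1}f_2$ at $P$. We use the ratio of the first coordinate to the second as a coordinate on $\PP(E'|_P)$, and likewise on $\PP(F|_P)$. The Laurent polynomials
$$\sigma_n=t^{i+1}\big(\alpha_{n+1}y^if_1+y^{i+1}(\beta_nf_1+f_2)\big),\qquad\theta_n=t^{i+2}y^i(y-1)(y-q)f_1$$
satisfy the gluing condition when
$$\alpha_{n+1}=-\frac{q^{i+2}+q^{-i-\ep}}{1-q},\qquad\beta_n=\frac{q^{i+1}+q^{-i-\ep}}{1-q}.$$
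They are regular in $t$. At $t=0$ they become $x^{i+1}(\beta_nf_1+f_2)$ and $x^{i+2}f_1$.

For $t\ne0$, the bundle $\mE_n$ contains $\sigma_j$ and $\theta_j$ for $j=n,n+2,\dots$. By \eqref{old}, their values at $t=0$ span the subspace given by $F_n(\beta_n)$, which has the same rank. So $\mE_n$ extends across $t=0$ with this limit. In $\mE_n/\mE_{n+2}$, give the coordinate $v$ to the line spanned by $\sigma_n+v\theta_n$. For $t\neq0$ this line is the point
\begin{equation}\label{zoom}
\alpha_{n+1}+qtv\in\PP(E'|_P).
\end{equation}
For $t=0$, the line $v=\infty$ is $\mF_{n+1}/\mE_{n+2}$.

Fix a target $(w,\Sigma)$. The order of $\alpha_c$ at $q=0$ is a strictly decreasing function of $c\ge0$, and the same holds for $\beta_c$. (In characteristic $2$ the order for $c=0$ is infinite.) Hence for general $q$ the $\alpha_c$ are pairwise distinct, and so are the $\beta_c$. Moreover, the cross-ratio of any four $\alpha_c$ degenerates as $q\to0$, so it is non-constant. We can therefore fix $q$ and $\psi_0\in PGL_2$ such that $\psi_0(\alpha_c)=w_c$ for $c\in S$, and $\psi_0(\alpha_c)\notin\Sigma$ for $c\in I(\mu)\setminus S$.

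Now apply the hypothesis to the target given by $(\beta_c)_{c\in R'}$ and the set of all $\beta_c$, $c\le M$. This gives a framed family $F$ over $U$ and a point $u\in U$. We choose $e_1,e_2$ compatibly with the framing. By Lemma \ref{schubert}, the full flag defined by the lines $\beta_c$ is transverse at $u$, with position $\la(\mu',R')$.

Introduce parameters $(v_c)\in\A^S$. Since $|S|\le3$, there is a map $\psi$ to $PGL_2$, defined near $t=0$, with
$$\psi(\alpha_c+qtv_c)=w_c\quad(c\in S),\qquad\psi|_{t=0}=\psi_0 .$$
We use $\psi$ as the framing of $E'$. Complete $\mE_\bullet$ to a full flag by choosing, at level $c$, the line
$$v=v_c\ \ (c\in S),\qquad \frac1v=\frac{qt}{\psi^{-1}(w_c)-\alpha_c}\ \ (c\in R\setminus S),\qquad v=\infty\ \ (c\notin R).$$
These choices are regular at $t=0$. For $t\ne0$ and $c\in R$, the chosen line is $w_c$ in the framing $\psi$, by \eqref{zoom}.

At $t=0$ we have exactly the family of Lemma \ref{exchange}(1). So there is a transverse point over $u$ with position $\la(\mu,R)$, and the stratum is smooth over the $t$-line at this point. Consider nearby points of the stratum with $t\neq0$. By Lemma \ref{schubert}, the family $E'$ is transverse there with profile $\mu$, and $(\ell_c)_{c\in R}$ is smooth with value $w$. For $c\in I(\mu)\setminus R$, the line $\ell_c$ differs from $v=\infty$, so its coordinate $v$ is a regular function on the stratum. By \eqref{zoom}, $\ell_c$ tends to $\psi_0(\alpha_c)$. Thus the target is attained. Stability follows from Lemma \ref{stab}.
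\end{proof}

\subsection{The Second Construction}
Let $n\ge1$ and $n\equiv\ep\pmod2$, and suppose $\mu(n+1)\ge1$ and $\mu(n-1)\le1$. Define $\mu'$ by lowering $\mu(n+1)$ by one and, if $n\ge2$, raising $\mu(n-1)$ by one. We call $\mu'$ the \textit{descent of $\mu$ at $n$}.

Take a framed family of genus $g-1$. Let $Z$ be the part of its stratum of profile $\mu'$ where it is transverse and (semi-)stable. Let $Y$ be the variety of triples $(z,b_+,b_-)\in Z\times\PP^1\times\PP^1$ with $b_+\ne b_-$ such that
$$b_+=\ell_{n-1}(z)\ \text{ if }n-1\in I(\mu'),\qquad b_-=\ell_{n+1}(z)\ \text{ if }n+1\in I(\mu').$$
If $b_+$ or $b_-$ is not constrained in this way, we call it \textit{free}. Let $H(\tau)\in PGL_2$ be multiplication by $\tau$ in a coordinate for which $b_+=\infty$ and $b_-=0$. For a level $c\ne n\pm1$, put
$$\tau_c=\frac{(1-q^{(c-n+1)/2})(1-q^{(c+n-1)/2})}{(1-q^{(c-n-1)/2})(1-q^{(c+n+1)/2})}.$$
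Choose $\kappa\in\{1,q\}$, and define $\ell^q:Y\to(\PP^1)^{I(\mu)}$ by
$$\ell^q_{n+1}=b_+,\qquad\ell^q_{n-1}=b_-,\qquad\ell^q_c=H(\tau_c/\kappa)\,\ell_c(z)\quad(c\ne n\pm1).$$
Each formula is used only if its level is single for $\mu$.

\begin{lem}\label{transfer}
For $q$ outside a finite set, the following holds. Any target attained by $\ell^q$ is attained by a framed family of genus $g$, at a transverse (semi-)stable point of profile $\mu$.
\end{lem}
\begin{proof}
Add $b_+\neq b_-$ to the parameters, and choose $e_1\in b_+$ and $e_2\in b_-$ at $P$. Complete $\mF_\bullet$ by the line $b_+$ at level $n-1$, by $b_-$ at level $n+1$, and by general lines elsewhere. By Lemma \ref{schubert} this full flag is transverse, and its stratum is locally $Y$. Its position is $\la(\mu,\emptyset)$ with the corner $n$ removed.

Write $n=2i_0+\ep$, introduce a parameter $s$, and use the bundle $E$ with
$$\Phi=\diag\big(q^{i_0}(1+ts),\ q^{-i_0-\ep}(1+ts)^{-1}\big).$$
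For $j=2i+\ep$, the subspace $\mE_j$ consists of the $p\in x^i\mO^2$ with
\begin{equation}\label{glue}
(q^i-\Phi)p_i+t(q^{i+1}-\Phi)p_{i+1}+t^2(q^{i+2}-\Phi)p_{i+2}+\dots=0 .
\end{equation}
For $j\ne\pm n$ this becomes $p_i=0$ at $t=0$, so $\mE_j$ tends to $\mF_j$. For $j=\pm n$, one of the two equations is divisible by $t$. After dividing, we again get two independent equations at $t=0$. For $j=n$ they are
$$sp^1_{i_0}=(q-1)p^1_{i_0+1},\qquad p^2_{i_0}=0 .$$
Now $\mF_{n-1}=\{p\in x^{i_0}\mO^2\mid p^2_{i_0}=0\}$ and $\mF_{n+1}=\{p\in x^{i_0+1}\mO^2\mid p^1_{i_0+1}=0\}$. So $s$ parametrizes all intermediate subspaces other than $\mF_n$. By Lemmas \ref{exchange}(1) and \ref{schubert}, the stratum $\tilde Y$ of profile $\mu$ for $\mE_\bullet$ is transverse, is smooth over the $t$-line, and has special fiber $Y$ near the point in question.

We compute the limits of the lines of $E$ on $\tilde Y$. Let $c=2i+\ep+1$ be single for $\mu$, and let $p$ be a local section of $W\cap\mE_{c-1}$ which is nowhere in $\mE_{c+1}$. For $t\ne0$ the line is spanned by $p_i$. If $c-1\ne\pm n$, then \eqref{glue} shows that $p_i/t$ is regular, with value
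\begin{equation}\label{T}
-(q^i-\Phi)^{-1}(q^{i+1}-\Phi)p_{i+1}\quad\text{at }t=0 .
\end{equation}
\begin{itemize}
\item Let $c\ne n\pm1$. At $t=0$ the vector $p_{i+1}$ spans $\ell_c(z)$, and the ratio of the diagonal entries in \eqref{T} is $\tau_c$. The limit is $H(\tau_c)\ell_c(z)$.
\item Let $c=n+1$. The position at $t=0$ is $\la(\mu,\emptyset)$, so $p\notin\mF_{n+1}$. Hence $p^1_{i_0}\ne0$, while $p^2_{i_0}=0$. The limit is $b_+$.
\item Let $c=n-1$. In the same way $p\notin\mF_{n-1}$ at $t=0$. If $n\ge2$, this means $p^2_{i_0}\neq0$, and only the first diagonal entry in \eqref{T} vanishes. If $n=1$, the limit equations of $\mE_{-1}$ are $p^1_{-1}=0$ and $sp^2_{-1}=(1-q)p^2_0$, so $p\notin\mF_0$ forces $p^2_{-1}\ne0$. In both cases the limit is $b_-$.
\end{itemize}
After changing the framing by $H(1/\kappa)$, the lines of $E$ thus define a morphism on $\tilde Y$ which restricts to $\ell^q$. We conclude by Remark \ref{open} and Lemma \ref{stab}.
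\end{proof}

Next we let $q$ tend to $0$. For $c>n+1$ we have $\tau_c\to1$. For $c<n-1$, put $h=(n-1-c)/2$. Then
\begin{equation}\label{eta}
\eta_c:=1-\frac{\tau_c}{q}=1-\frac{(1-q^h)(1-q^{h+c})}{(1-q^{h+1})(1-q^{h+c+1})}
\end{equation}
vanishes at $q=0$ to order at least $h$, and to order exactly $h$ if $c>0$.

\begin{prop}\label{second}
Let $\mu'$ be the descent of $\mu$ at $n$, and let $R\subset I(\mu)$. In each case below there is a set $R'\subset I(\mu')$, of the stated size, such that $(g,\mu,R)$ is (weakly) realizable whenever $(g-1,\mu',R')$ is.
\begin{enumerate}
\item On one of the two sides of $n$, the profile $\mu$ has at most one single level. Then $|R'|\le|R|$. If both $n-1$ and $n+1$ lie in $R$, then $|R'|\le|R|-2$ for $n\ge2$, and $|R'|\le|R|-1$ for $n=1$.
\item The word $\mu$ ends in $01$, $n=c_1-1$ and $|R|\ge4$. Then $|R'|=|R|-1$.
\end{enumerate}
\end{prop}
\begin{proof}
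Fix a target $(w,\Sigma)$.

(1) Restrict to the open subset of $Y$ where the points $\ell_c(z)$ and the free points among $b_\pm$ are pairwise distinct. There $\ell^q$ extends across $q=0$. If $\mu$ has at most one single level above $n$, take $\kappa=q$. Then $\ell^0_c=b_+$ for $c>n$, and $\ell^0_c=\ell_c(z)$ for $c<n-1$. Otherwise take $\kappa=1$. Then $\ell^0_c=b_-$ for $c<n$, and $\ell_c^0=\ell_c(z)$ for $c>n+1$.

Either way, every component of $\ell^0$ is one of the $\ell_{c'}(z)$ or a free point, and none of these is used twice. Let $R'$ be the set of levels $c'$ used by elements of $R$. By hypothesis we may give these $\ell_{c'}$ the values required by $w$, keeping the others distinct and outside $\Sigma$. A free point is given the value required by $w$ if there is one, and a general value otherwise. Then $\ell^0$ attains the target, and Remark \ref{open} and Lemma \ref{transfer} apply. If $n\pm1\in R$, then $b_-$ is free, and so is $b_+$ when $n\ge2$. This gives the bounds.

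(2) Here $b_+=\ell_{n-1}(z)$ and $b_-$ is free. Every single level of $\mu$ other than $n+1$ is below $n-1$. Let $e>0$ be the largest element of $R\setminus\{n+1\}$. Let $R'$ be $R\setminus\{e\}$, with $n+1$ renamed $n-1$ if it occurs. Choose $z_0\in Z$ attaining the corresponding target, with the same $\Sigma$.

Near $z_0$, choose a coordinate $\zeta$ on $\PP^1$, depending on $z$, with $\zeta(b_+)=\infty$. Take $\kappa=q$, and put $\zeta(b_-)=v/\eta_e$ with a new parameter $v\ne0$. For $c<n-1$,
$$\zeta(\ell^q_c)=(1-\eta_c)\,\zeta(\ell_c)+v\,\eta_c/\eta_e .$$
By \eqref{eta}, $\ell^q$ extends across $q=0$ as a morphism in $(z,v,q)$. At $q=0$, the lines below level $e$ are unchanged, $\zeta(\ell_e)$ is translated by $v$, and the lines at levels $e<c<n-1$ go to $b_+$. Since $w_e$ differs from $\ell_e(z_0)$ and from $\ell_{n-1}(z_0)$, there is $v_0\ne0$ with $\ell^0_e(z_0,v_0)=w_e$. The map $(\ell^0_c)_{c\in R}$ is smooth at $(z_0,v_0)$. So the locus $\{\ell^q_c=w_c,\ c\in R\}$ contains a curve $\Gamma$ through $(z_0,v_0,0)$ on which $q$ is a local parameter.

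It remains to check the open conditions at a general point of $\Gamma$. Only the levels $e<c<n-1$ need attention. For these, the functions $\zeta(\ell_c^q)$ have poles of pairwise different orders along $\Gamma$. So these lines differ from each other, from $b_+$, and from the remaining lines. If one of them stayed in $\Sigma$, it would be constantly equal to its limit $\ell_{n-1}(z_0)$. This point lies in $\Sigma$ only if $n+1\in R$. But then $b_+$ is constant on $\Gamma$ and would equal that line, a contradiction. Now apply Lemma \ref{transfer}.
\end{proof}

\subsection{The Third Construction}
\begin{prop}\label{third}
Let $\ep=0$ and $\mu(1)=2$. Define $\mu'$ by changing $\mu(1)$ to $0$. If $(g-1,\mu',R)$ is (weakly) realizable, so is $(g,\mu,R)$.
\end{prop}
\begin{proof}
Use $E$ with $\Phi=1+tA$, where $\operatorname{tr}A+t\det A=0$. These pairs $(A,t)$ form a variety which is smooth over the $t$-line near $t=0$. By \eqref{glue}, $\mE_j$ tends to $\mF_j$ for $j\neq0$, and $\mE_0$ tends to $\{p\in\mO^2\mid Ap_0=(q-1)p_1\}$. As $A$ runs through the traceless matrices, these are exactly the Lagrangians of Lemma \ref{exchange}(2). So the stratum of profile $\mu$ is transverse and smooth over the $t$-line, and its special fiber is the stratum of $\mu'$. For $c\ge3$ the matrix in \eqref{T} is a non-zero scalar when $q$ is general, so the lines of $E$ tend to those of $F$. Apply Remark \ref{open} and Lemma \ref{stab}.
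\end{proof}

\section{Final Conclusion}
Call $(g,\mu)$ \textit{exceptional} if it is one of (E1)--(E4). In terms of words, with $g\ge5$, $i\ge0$, $p\ge1$, and $\delta$ either the empty word or $1$, these are
\begin{equation}\label{words}
\begin{aligned}
\rho=0:&\quad 0^i12^p\delta,\quad *0^i12^p\delta,\quad *2^p\delta\ \ \text{(E1)};\qquad 12^p11\ \ \text{(E2)};\qquad 212^p\delta\ \ \text{(E3)};\\
\rho=1:&\quad 12^p\delta\ \ \text{(E4)}.
\end{aligned}
\end{equation}
Each has at most three single levels.

\begin{defn}
A triple $(g,\mu,R)$ with $g\ge2$ is \tb{admissible} if $\rho(g,\mu)\ge\max(0,|R|-3)$, all the $(\mathrm I_j)$ hold, $(g,\mu)$ is not exceptional, and $(g,\mu)\ne(2,2),(3,21)$.
\end{defn}

\subsection{The Base Cases}
\begin{prop}\label{base}
Every admissible triple with $k\le2$ is realizable.
\end{prop}
\begin{proof}
There are at most three single levels. So there is no restriction on $R$, and Proposition \ref{second}(1) applies to every descent. All statements below hold for every $R$, and the first construction is used with $S=R$.

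The empty word is weakly realizable in genus $0$ and $1$: take $\mO(-1)^{\oplus2}$, and $L\oplus L^{-1}$ for a general $L$ of degree $0$. Starting from genus $0$, the first construction shows that $(1,*)$ is realizable. The third shows that $(1,2)$ is weakly realizable, and then the second shows that $(2,11)$ is weakly realizable. We now use induction on $g\ge2$.

If $k=0$, or if $k=1$ and $c_1=1$, use the first construction; it leads to $k=0$. If $k=1$ and $c_1\ge2$, descend at $c_1-1$.

Let $k=2$ and $c_1=c_2=c$. Then $g\ge3$. If $c=1$, use the third construction. Otherwise descend at $c-1$. This preserves $\rho$. The result satisfies $(\mathrm I_1)$, because $c\le g$ and $2c\le3g-4$ imply $c\le2g-4$.

Let $k=2$ and $c_1>c_2$. Again $g\ge3$. If $g=3$, the word is $11$ or $*11$, and the first construction leads to $(2,*1)$ or $(2,11)$. If $g\ge4$, then $\rho\ge g-3\ge1$. Use the first construction if $c_1\le2g-3$, and descend at $c_1-1$ if $(c_1,c_2)=(2g-2,2)$. Both lower $\rho$ by one and give admissible triples.
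\end{proof}

\subsection{Summary of the Main Results}
\begin{thm}\label{real}
Every admissible triple is realizable.
\end{thm}
\begin{proof}
If $k\ge3$ then $|\mu|\ge6$, so admissibility forces $g\ge4$. The theorem follows by induction on $g$ from Proposition \ref{base} and Proposition \ref{comb} in the appendix.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The conditions are necessary by Propositions \ref{nec1} and \ref{nec2}. Suppose they hold, and assume first that $(g,\mu)\ne(3,21)$. Then $(g,\mu,\emptyset)$ is admissible. So some family on a rational nodal curve is transverse at a stable bundle of profile $\mu$.

Bundles with determinant $\oo_C(-\ep P)$ form a stack which is smooth, of relative dimension $3g-3$, over the stack of irreducible nodal pointed curves. Apply the two observations after Lemma \ref{schubert} to a smooth chart. They show that the stratum of $\mu$ is smooth over the stack of curves at our bundle, of relative dimension $\rho$. Stability is open. Hence, for a general smooth $(C,P)$, the scheme $B^\ep_a(C,P)$ has a smooth point at which its dimension is $\rho$.

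For $(3,21)$, realize $(3,*11,\{0\})$, and complete the flag by the same line $w_0$ at every level. The full flag is transverse with position $\{1,2,4\}=\la(21,\{3\})$. Its members of even index are the twists of the semi-stable bundle $F_0(w_0)$. By Lemma \ref{schubert} they form a transverse half flag of profile $21$. Deform as before. A semi-stable bundle of degree $4$ with three sections on a non-hyperelliptic curve of genus $3$ is stable, so we are done.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Take $\ep\equiv m\pmod 2$ and $\la=[m+1,m+k]$. The inequalities $(\mathrm I_j)$ follow from $m\le g-1$ if $k\le2$. If $k\ge3$ they follow from Lemma \ref{auto}, since $(\mathrm I_3)$ implies $(\mathrm I_1)$. The only intervals among (E0)--(E4) are the cases we excluded. So we obtain a stable $F$ at which the half flag is transverse, and $F_m$ has determinant $\oo_C(-mP)$ and exactly $k$ sections.

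Now let $D$ vary in $\sy^mC$, and consider bundles $E$ with determinant $\oo_C(-D)$. In the symplectic space $E(D+MP)/E(-MP)$, the subspace $H^0(E(D+MP))$ is Lagrangian, and $E/E(-MP)$ plays the role of $\mF_m$. As in Lemma \ref{schubert}, the locus $h^0(E)=k$ is cut out by $|\la|=\binom{k+1}2+km$ equations. Over $D=mP$ it agrees near $F_m$ with the stratum of $F$, because the position $\la$ is open among Lagrangians meeting $\mF_m$ in dimension $k$. So the locus is smooth over $\sy^mC$ at $F_m$, of relative dimension $\rho$.
\end{proof}

\appendix
\section{Technical Results in the Induction Step}
\begin{lem}\label{auto}
Suppose $\rho(g,\mu)\ge0$ and $k\ge2$. If $k=2$, put $c_3=0$.
\begin{enumerate}
\item If $c_1-c_2\le4$, then $(\mathrm I_j)$ holds for all $j\ge3$.
\item If $c_1+c_2-2c_3\le10$, then $(\mathrm I_2)$ holds.
\end{enumerate}
\end{lem}
\begin{proof}
Inequality $(\mathrm I_j)$ says that the integer $\Delta_j=(c_1+c_j)/2+j-2$ is at most $g$. As $3g\ge|\mu|+3$, it suffices to show $|\mu|-3\Delta_j\ge-5$. For (2), use $|\mu|\ge c_1+c_2+c_3$.

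For (1), let $\la_1>\la_2>\cdots$ be the elements of $\la(\mu,\emptyset)$, and put $i=j-2$. Then
$$\la_1+\la_2-\tfrac32c_1\ge\tfrac12\la_2-2\ge\tfrac12(c_j+i)-2,\qquad\la_3+\dots+\la_j\ge ic_j+\tbinom i2 .$$
Hence $|\mu|-3\Delta_j\ge(i-1)c_j+\frac12i^2-3i-2\ge\frac12(i-2)^2-5$.
\end{proof}

\begin{prop}\label{comb}
Let $(g,\mu,R)$ be admissible, with $g\ge4$ and $k\ge3$. Then one of Propositions \ref{first}, \ref{second}, \ref{third} reduces it to an admissible triple $(g-1,\mu',R')$.
\end{prop}

The proof occupies the rest of the appendix. Primes refer to the new triple, and $\la=\la(\mu,R)$.

\subsection{Preliminary Reductions}
Call $\mu$ \textit{crowded} if $c_1-c_2\le2$ and $c_2-c_3\le2$. A word which is not crowded ends in $01$, $02$ or $011$.

The first construction changes each $c_j$ by $\pm1$. The second lowers one $c_j$ by $2$. In both, a level that reaches $0$ is deleted. The third deletes the last two $c_j$, and will only be used when $k\ge4$. Once we know $\rho'\ge0$, Lemma \ref{auto} therefore gives the following.
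\begin{itemize}
\item If $\mu$ is crowded, then $\mu'$ satisfies $(\mathrm I_j)$ for all $j\ge2$.
\item If $\mu$ ends in $02$ or $011$, only $(\mathrm I_2)$ has to be checked. It holds if $c_1+c_2$ drops by at least $2$.
\end{itemize}
We always have $k'\ge3$, or else $k'=2$ and $c_2'\ge2$. So $(\mathrm I_1)$ follows from the other inequalities.

Finally, the pair $(3,21)$ will not arise. If $g=4$ then $|\mu|\le9$, so $|R|\le3$. In that case the first construction is used with $S=R$, which gives $1\notin\la(\mu',R')$ when $\ep=1$. The descents used give a word containing $11$ or $*$, and the third construction gives a word beginning with $0$.

\subsection{Words Ending in 02}
Descend at $c_1-1$, using Proposition \ref{second}(1). This replaces $02$ by $11$, preserves $\rho$, and lowers $c_1+c_2$ by $2$. By \eqref{words}, the result is exceptional only if $\mu=12^p02$ and $\rho=0$.

In that case use the first construction with $S=R$. It gives $\mu'=*12^{p-1}111$, with $\rho'=0$ and $|R'|=3$. This word is crowded and has five single levels, so the triple is admissible by Lemma \ref{auto}.

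From now on $\mu$ does not end in $02$.

\subsection{At Most Three Prescribed Lines}
Suppose $|R|\le3$. Let $s$ be the number of runs of $\la^0=\la(\mu,\emptyset)$. Try the first construction with $S=R$. Then $\la(\mu',R')=\la^0$, $|R'|=s$ and $\rho'=\rho+s-3$.

If $\mu$ is not crowded, its top level is single, so $c_1$ drops by one. The maximum of $c_j+2j$ over $j\ge2$ also drops by one, since $c_j$ rises only when $c_j=c_{j+1}$. So the inequalities hold. The new triple is therefore admissible, except in two cases.

\smallskip\noindent\tb{Case 1:} $\rho+s\le2$. As $k\ge3$, there is a double level. If the first run has length at least two, it begins with a double level. Otherwise $s=2$, $\rho=0$, and the second run begins with a double level. That level is preceded by the letter $0$, since $\mu$ is not as in (E1), and at most one single level lies above it.

\smallskip\noindent\tb{Case 2:} $(g-1,\mu')$ is exceptional. All corners of $\la^0=\la(\mu',R')$ lie in $R'$. This rules out (E3), where $0$ would be a corner.

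For (E2) it forces $1\in R'$, and $\mu$ is one of $*2^p12$, $*2^p01$, $*2^p111$.

For (E1), and for (E4) with $n=1$, it forces $n\in R'$. Then $\la^0$ is $[n+1,N]$ or $[n+1,N-1]\cup\{N+1\}$, possibly with the element $1$ added if $n\ge2$ is even. If $n=2$ and $1$ is added, then $\rho=3-s$ and $(g,\mu)$ is (E4) or (E2), which is excluded. Otherwise the lowest double level is $n+1$. It is not preceded by the letter $1$, and at most one single level lies below it.

\smallskip
In both cases, the lowest double level $c$ either equals $1$ or is preceded by $0$ or $*$, and on one side of it there is at most one single level. If $c=1$, use the third construction. Otherwise descend at $c-1$ by Proposition \ref{second}(1). Then $\rho'=\rho$ and $|R'|\le3$.

If $c=1$, then $k\ge4$, as promised. This is clear in Case 2. In Case 1, $k=3$ would give $|\mu|=c_1+3\le2g$, so $\rho\ge1$ and $s=1$. But then $\mu=21$ and $\rho=3g-9\ge3$, a contradiction.

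We check that the result is not exceptional, using \eqref{words}.
\begin{itemize}
\item If $c\ge3$, it contains $11$ with no letter $2$ before it. No exceptional word does.
\item If $c=2$, it could only be $*12^p\delta$ with $\rho'=0$. Then $\mu$ would be as in (E1).
\item If $c=1$, we would have $\mu=20^i12^p\delta$ and $\rho=0$. For $i=0$ this is (E3). For $i\ge1$ it has three runs, and it occurs in neither case.
\end{itemize}

If $\mu$ is not crowded, then in both cases $\la^0$ consists of one run of length at least two and one further element above it. So $c=c_k$, and $c_j+2j\le c_k+2k-2$ for $2\le j<k$. Our step lowers $c_k$ by $2$ or deletes it. Hence the inequalities hold in genus $g-1$.

\subsection{At Least Four Prescribed Lines}
Suppose $|R|\ge4$, so that $|\la|\le3g$. Call $\la$ \textit{blocked} if $\ep=1$ and $\{1,3\}\subset\la$. We make two observations on the first construction with $|S|=3$. Write $\la'=\la(\mu',R')$.

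\smallskip\noindent\tb{(a)} \textit{If $|R'|\ge3$, then $\rho'\ge|R'|-3$ and the result is not exceptional.} The inequality says $|\la'|\le3g-3$. If $\mu'$ were exceptional, it would be $*0^i12^p1$ or $12^p11$, with $R'=I(\mu')$. Then every corner of $\la'$ would lie in $R'$. But an element of $R\setminus S$ is a corner of $\la'$ of the other parity.

\smallskip\noindent\tb{(b)} \textit{Let $c\in S$ be positive, and suppose $S$ contains all positive elements of $R$ below $c$. Suppose also that $0\in S$ or that $\la$ is not blocked. Then $c$ ends a run of $\la'$ whose corner lies in $R'$.} Otherwise that corner would lie in $R\setminus S$, hence would be $0$. The run would be $[1,c]$, and $\la$ would be blocked.

\smallskip\noindent\tb{Case 1:} $\mu$ ends in $01$. Use Proposition \ref{second}(2). Both $\rho$ and $|R|$ drop by one, and $c_1$ drops by $2$. There are still at least four single levels. So the result is admissible.

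\smallskip\noindent\tb{Case 2:} $\mu$ ends in $011$. Let $T=R\cap\{c_1,c_2\}$. If $|T|=2$ and $|R|\ge5$, descend at $c_1-1$ by Proposition \ref{second}(1). Then $\rho'=\rho-2\geq0$, $|R'|\le|R|-2$, and $c_1$ drops by $2$. The new word ends in $02$, so it is not exceptional.

Otherwise use the first construction with $S=T\cup S_0$, where $S_0\subset R\setminus T$ has $3-|T|$ elements. Then $c_1+c_2$ drops by $2$, and $c_1-1,c_2-1\in R'$. By (a), it suffices to find one more element of $R'$.

If $\la$ is not blocked, let $S_0$ consist of the smallest positive elements of $R$. If $\la$ is blocked and $|T|\le1$, let it consist of the smallest elements of $R$, including $0$. In both cases (b) applies.

There remains the case where $\la$ is blocked, $|T|=2$ and $|R|=4$. If $2\in\la$, take $S_0=\{0\}$; then $1\in R'$. If $2\notin\la$, then $R=\{0,2,c_2,c_1\}$, and we take $S_0=\{2\}$. If $k\ge4$, the least element of $\la$ above $3$ is a level of $\mu$ and begins a run of $\la'$, which gives the required corner. If $k=3$, then $\la'=\{1,2,c_2,c_1\}$ with $c_2\ge6$, so $g\ge7$ by $(\mathrm I_2)$. Here $|R'|=2$ and $|\mu'|=c_1+c_2+1\le2g+1\le3g-6$. The word $\mu'=20^i11$ is not exceptional, so the result is again admissible.

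\smallskip\noindent\tb{Case 3:} $\mu$ is crowded. If $\la$ is not blocked, use the first construction with the three smallest positive elements of $R$. By (b) and (a), the result is admissible.

If $\la$ is blocked, descend at $1$ by Proposition \ref{second}(1). If $2\in\la$, then $\rho'=\rho$ and $\mu'$ has at least five single levels, so we are done. If $2\notin\la$, then $0,2\in R$, $\rho'=\rho-1$ and $|R'|\le|R|-1$. The result is admissible unless it is exceptional. Since $|R|\ge4$, this happens only if $\mu=*10^i12^p1$ and $R=I(\mu)$, that is,
$$\la=\{1,3\}\cup[n+1,N-1]\cup\{N+1\}\qquad(n\ge4,\ N\ge n+4).$$
In that case use the first construction with $S=\{0,2,n\}$ instead. Then $1,n-1,n+1\in R'$, and (a) applies. This completes the proof of Proposition \ref{comb}.\qed

\end{document}
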